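\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Int}{int}

\begin{document}

\title[Hypersurfaces with Preassigned Curvature]
{Closed Hypersurfaces with\\ Preassigned Curvature of Arbitrary Sign}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed connected $n$-manifold, $n\ge3$, which embeds in $\R^{n+1}$ with positive $k$-th mean curvature, $2\le k\le n$. We show that a nonconstant smooth function $f$ is the $k$-th mean curvature of a smooth embedding of $M$ if and only if $\max f>0$ and $\min f/\max f$ is less than a positive pinching invariant of $M$. In particular, every function which changes sign occurs, with no assumption on its zeros or critical points. For $k=2$ this is a theorem of Kazdan--Warner type for the scalar curvature of hypersurfaces. On the sphere the only condition is $\max f>0$. For $k=n$ this solves Gluck's generalized Minkowski problem for smooth curvature functions of arbitrary sign.
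\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the functions which occur as curvatures of closed hypersurfaces. Let $M$ be a closed connected $n$-manifold and $X:M\to\R^{n+1}$ be a smooth embedding. We write $A_X$ for its shape operator with respect to the outer normal, positive on round spheres, and $\sigma_k(X)=\sigma_k(A_X)$ for the $k$-th elementary symmetric function of the principal curvatures. Thus $2\sigma_2(X)$ is the scalar curvature and $\sigma_n(X)$ is the Gauss--Kronecker curvature. Given a function $f$, we look for an embedding with
\begin{equation}\label{1.1}
\sigma_k(X)=f\quad\text{on }M.
\end{equation}
For $k\ge2$, the operator $\sigma_k$ is fully nonlinear. On normal variations it is elliptic if $f>0$ on $M$, and in general it is of mixed type if $f$ changes sign.

For $k=n$, (\ref{1.1}) is the generalized Minkowski problem. Gluck \cite{G72} solved it on $S^n$, $n\ge2$, for all continuous \emph{positive} $f$; see also \cite{G75}. Its analogue for plane curves is the converse of the four vertex theorem, which was proved for positive curvature by Gluck \cite{G71} and for curvature of arbitrary sign by Dahlberg \cite{Da}. An account of these results is given in \cite{DGPV}. For Riemannian metrics, Kazdan and Warner \cite{KW} determined the scalar curvature functions of every closed manifold. To our knowledge, neither Dahlberg's theorem nor that of Kazdan and Warner has been extended to hypersurfaces of higher dimension.

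Even the local problem is delicate at a zero of $f$. For surfaces, Arnold \cite{Ar} realized the germs having a critical point of finite multiplicity. The existence results for degenerate Monge--Amp\`ere equations, such as those of Lin \cite{L85,L86}, Hong and Zuily \cite{HZ} and Han \cite{Ha}, restrict the sign or the zeros of the right-hand side. Without restrictions, such equations may have no smooth local solutions \cite{Kh}. This was recently shown to happen for the isometric embedding of surfaces as well \cite{OA}.

We first state our result for the sphere.

\begin{thm}\label{T1}
Let $n\ge3$ and $2\le k\le n$. A smooth function $f$ on $S^n$ equals $\sigma_k(X)$ for some smooth embedding $X:S^n\to\R^{n+1}$ if and only if $f$ is positive at some point.
\end{thm}

In particular, every smooth germ is the Gauss--Kronecker curvature of a smooth parametrized hypersurface. To treat other manifolds, suppose that $M$ admits an embedding with $\sigma_k>0$ and set
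$$\delta_k(M)=\sup\Big\{\frac{\min\sigma_k(X)}{\max\sigma_k(X)};\ X \text{ is an embedding with }\sigma_k(X)>0\Big\}\in(0,1].$$

\begin{thm}\label{T2}
Let $n\ge3$, $2\le k\le n$ and $M$ be a closed connected $n$-manifold which admits an embedding in $\R^{n+1}$ with $\sigma_k>0$. For a nonconstant $f\in C^\infty(M)$, there exists a smooth embedding satisfying (\ref{1.1}) if and only if
\begin{equation}\label{1.2}
\max f>0\quad\text{and}\quad\min f<\delta_k(M)\max f.
\end{equation}
In particular, (\ref{1.1}) is solvable whenever $\min f\le0<\max f$.
\end{thm}

Round spheres realize the positive constants and give $\delta_k(S^n)=1$, so Theorem \ref{T1} follows. By a theorem of Ros \cite{Ro}, constants occur on no other manifold. The hypothesis on $M$ holds for the boundary of a thin tube around any closed connected submanifold of dimension at most $n-k$. For example, every smooth function which changes sign on $T^{n-2}\times S^2$ is the scalar curvature of an embedding in $\R^{n+1}$. The last assertion of Theorem \ref{T2} can fail without this hypothesis; see Remark \ref{R}. We do not compute $\delta_k(M)$ for manifolds other than the sphere.

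The proof uses throughout that $\sigma_k(X\circ\psi)=\sigma_k(X)\circ\psi$ for any diffeomorphism $\psi$, as do \cite{G72} and \cite{KW}. We choose a ball $B$ on which $f>0$ and treat $M\setminus B$ and $B$ one after the other.

In an elliptic region, we construct diffeomorphisms $\psi$ such that $f\circ\psi$ oscillates rapidly in one direction around a prescribed average. Since $\sigma_k$ is affine along rank one matrices, the oscillation can be matched by a corrugation of the hypersurface, as in convex integration \cite{Gr}. An exact solution is then obtained from the estimates of Kim and Krylov \cite{KK}. If $k<n$, this method also covers $M\setminus B$, once the hypersurface is deformed so that the equation stays elliptic there for all values of $f$.

If $k=n$, a change of type cannot be avoided. Following Dahlberg's idea of confining the negative curvature to small arcs, we place $M\setminus B$ in a thin strip on a round sphere. The linearized equation in the strip changes type across an arbitrary closed set. However, because of the freedom to reparametrize, it has to be solved only modulo the first derivatives of $f$. We prove a Carleman estimate in which every unfavorable term contains one of these derivatives as a factor.

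Section \ref{S2} treats the elliptic regions and Section \ref{S3} contains the deformation needed for $k<n$. For $k=n$, the linear equation is solved in Section \ref{S4} and the nonlinear one in Section \ref{S5}. These results are combined in Section \ref{S6}.

A \emph{closed ball} in a manifold is a smoothly embedded closed $n$-disc. We use the disc theorem \cite{Pa} in the following form. In a connected oriented manifold of dimension at least two, two equally oriented embeddings of a finite disjoint union of closed $n$-discs differ by a compactly supported diffeomorphism.

\section{Corrugations in Elliptic Regions}\label{S2}

The goal of this section is to change the curvature function inside a region where the equation is elliptic.

For a symmetric matrix $A$, let $T(A)=\partial\sigma_k/\partial A$ be the Newton tensor. Then
\begin{equation}\label{2.1}
\sigma_k(A+s\,\xi\otimes\xi)=\sigma_k(A)+s\langle T(A)\xi,\xi\rangle.
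\end{equation}
An \emph{elliptic set} is an open set of symmetric matrices, invariant under orthogonal conjugation, on which $T>0$. Given an interval $J$ and elliptic sets $\cO\subset\cO'$, we write $\cO\prec\cO'$ if
$$A\in\cO,\quad \sigma_k(A)\in J,\quad\sigma_k(A+s\,\xi\otimes\xi)\in J
\quad\Longrightarrow\quad A+s\,\xi\otimes\xi\in\cO'.$$
The component $\Gamma_k$ of $\{\sigma_k>0\}$ containing the identity is an elliptic set and a convex cone \cite{Ga}. By (\ref{2.1}), $\Gamma_k\prec\Gamma_k$ for $J=(0,\infty)$.

Let $U\subset M$ be a connected open set with smooth nonempty boundary, and let $X_0$ be an embedding such that
\begin{equation}\label{2.2}
d\sigma_k(X_0)\ne0\quad\text{on }\partial U.
\end{equation}
Consider the embeddings $X$ which, together with their outer normals, agree with $X_0$ outside a compact subset of $U$, and which satisfy $A_X\in\cO$ in $U$. We denote by $\cR(\cO)$ the set of their curvatures $\sigma_k(X)$. It is invariant under diffeomorphisms compactly supported in $U$.

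\begin{thm}\label{T2.1}
There exists an integer $N$, depending only on $U$, with the following property. Suppose $f\in C^\infty(M)$ agrees with $h=\sigma_k(X_0)$ outside a compact set $K\subset U$ and
$$\inf_Uf<h<\sup_Uf\quad\text{on }K.$$
If $\cO_0\prec\cdots\prec\cO_N$ for an interval $J\supset f(U)$ and $A_{X_0}\in\cO_0$ in $U$, then $f\in\cR(\cO_N)$.
\end{thm}

Two lemmas are needed. Local coordinates are written $z=(x,y)\in\R\times\R^{n-1}$.

\begin{lemma}\label{L2.2}
Let $h\in\cR(\cO)$ and $K\subset U$ be compact.

{\rm(i)} If $\eta$ is smooth, supported in $K$ and small in $C^1$, then $h+\eta\in\cR(\cO)$.

{\rm(ii)} Suppose $K$ lies in a chart and $\cO\prec\cO'$. Let $F(z,t,\ve)$ be smooth on $M\times\R\times[0,1]$, of period $1$ in $t$, and equal to $h(z)$ for $z\notin K$. Assume
$$\int_0^1F(z,t,0)\,dt=h(z),\qquad F(z,t,0)\in J\quad\text{for }z\in K.$$
Then $F_\lambda(z)=F(z,\lambda x,1/\lambda)$ belongs to $\cR(\cO')$ for all large $\lambda$.
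\end{lemma}

\begin{proof}
Let $X$ realize $h$, with outer normal $\nu$, and set $\cS(u)=\sigma_k(X+u\nu)$. The linearization at $0$ is the symmetric elliptic operator
$$L_0\rho=-\operatorname{div}(T\nabla\rho)-\operatorname{tr}(TA_X^2)\rho,\qquad T=T(A_X);$$
see \cite{Re}. Push $\partial U$ into $U$ by a small distance. By unique continuation, each Dirichlet eigenvalue of $L_0$ is strictly monotone in this distance. Hence there is a smooth domain $D$, with $K\subset D\Subset U$ and $dh\ne0$ on $\partial D$, for which $0$ is not a Dirichlet eigenvalue.

We first explain why it is enough to solve the equation in $D$. Suppose $\cS(u_j)=h_j$ in $D$, where $u_j$ is smooth and $h_j=h$ outside $K$. Suppose also that $u_j\to0$ in $C^1(\bar D)$ and in $C^{2,\alpha}$ near $\partial D$. Take $\chi\in C_c^\infty(D)$ equal to $1$ outside a thin collar of $\partial D$. Then $X+\chi u_j\nu$ is an embedding for large $j$, with curvature $h_j+\eta_j$. Here $\eta_j$ is supported in a fixed compact subset of the collar, and $\eta_j\to0$ in $C^\infty$ by interior regularity. Since $dh\ne0$ there, the implicit function theorem along the gradient lines of $h$ gives diffeomorphisms $\psi_j\to\mathrm{id}$, supported in the collar, with $(h_j+\eta_j)\circ\psi_j=h_j$. So $h_j$ is the curvature of $(X+\chi u_j\nu)\circ\psi_j$.

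Now (i) follows from the inverse function theorem in $C^{2,\alpha}(\bar D)$ with zero boundary values.

For (ii), let $W(z,t)$ be the periodic solution with mean zero of
$$-\langle T\nabla x,\nabla x\rangle W_{tt}=F(z,t,0)-h(z).$$
It vanishes for $z\notin K$. Set $u_\lambda=\lambda^{-2}W(z,\lambda x)$. The shape operator of $X+u_\lambda\nu$ is $A_X-W_{tt}\nabla x\otimes\nabla x+O(1/\lambda)$. By (\ref{2.1}), its leading term has $\sigma_k$ equal to $F(z,\lambda x,0)$, and stays in a compact subset of $\cO'$ for $z\in\bar D$. Therefore
\begin{equation}\label{2.3}
\|\cS(u_\lambda)-F_\lambda\|_{C^\alpha}\le C\lambda^{\alpha-1}.
\end{equation}
We fix $\alpha=1/10$ and $p=10n$.

Let $L_\lambda=\cS'(u_\lambda)$. These operators are uniformly elliptic with bounded coefficients, and they equal $L_0$ outside $K$. In the chart, their coefficients are uniformly Lipschitz in $y$. By \cite{KK}, the $W^{2,p}$ estimate for $p>2$ holds for such operators with no regularity in $x$. With a partition of unity, we get
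\begin{equation}\label{2.4}
\|\rho\|_{W^{2,p}(D)}\le C(\|L_\lambda\rho\|_{L^p(D)}+\|\rho\|_{L^p(D)})\quad\text{if }\rho=0\text{ on }\partial D,
\end{equation}
with $C$ independent of $\lambda$.

We claim that the last term can be dropped for large $\lambda$. Otherwise, along a sequence $\lambda\to\infty$, there are $\rho_\lambda$ of norm one in $W^{2,p}$, vanishing on $\partial D$, with $L_\lambda\rho_\lambda\to0$ in $L^p$. We may assume that $\rho_\lambda\to\rho$ weakly in $W^{2,p}$ and strongly in $W^{1,p}$. By (\ref{2.4}), $\rho\neq0$. Since $\cS(z,u,Du,D^2u)$ is affine in $u_{xx}$,
$$L_\lambda=L_0+W_{tt}(z,\lambda x)L_1+O(1/\lambda),$$
where $L_1$ is a fixed second order operator without a $\partial_x^2$ term. Each second order term of $L_1$ can thus be integrated by parts in $y$. As $W_{tt}(z,\lambda x)$ and its $y$-derivatives tend weakly to zero, $W_{tt}L_1\rho_\lambda\to0$ in distributions. Hence $L_0\rho=0$, contrary to the choice of $D$.

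Apply the Schauder estimates on balls of radius $1/\lambda$ to $\rho$ minus its linear Taylor polynomial, and those for $L_0$ near $\partial D$. This gives
$$\|\rho\|_{C^{2,\alpha}}\le C(\|L_\lambda\rho\|_{C^\alpha}+\lambda^\alpha\|\rho\|_{C^2}).$$
We insert the interpolation inequality $\|\rho\|_{C^2}\le C(t^\alpha\|\rho\|_{C^{2,\alpha}}+t^{-n/p}\|\rho\|_{W^{2,p}})$, with $t$ a small multiple of $1/\lambda$. By the claim and the Fredholm alternative, the Dirichlet problem for $L_\lambda$ has an inverse $C^\alpha\to C^{2,\alpha}$ of norm at most $C\lambda^{2\alpha}$. Moreover, as operators $C^{2,\alpha}\to C^\alpha$,
$$\|\cS'(u_\lambda+\rho)-L_\lambda\|\le C\lambda^\alpha\|\rho\|_{C^{2,\alpha}}\quad\text{for }\rho\text{ small in }C^{2,\alpha}.$$
In view of (\ref{2.3}), the map $\rho\mapsto\rho-L_\lambda^{-1}(\cS(u_\lambda+\rho)-F_\lambda)$ preserves a ball of radius $C\lambda^{3\alpha-1}$ and has Lipschitz constant $O(\lambda^{6\alpha-1})$ there. Its fixed point $\rho_\lambda$ is smooth, tends to $0$ in $C^{2,\alpha}$ and satisfies $\cS(u_\lambda+\rho_\lambda)=F_\lambda$. The shape operator of $X+(u_\lambda+\rho_\lambda)\nu$ lies in $\cO'$ for large $\lambda$, and the cutoff argument above proves (ii).
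\end{proof}

\begin{lemma}\label{L2.3}
Let $f,h\in C^\infty(M)$, $f(U)\subset J$ and $\cO\prec\cO'$. Let $0\le\chi\le1$ be a smooth function supported in a closed ball $Q\subset U$. Suppose there are $p_\pm\in U\setminus Q$ with
$$f(p_-)<h<f(p_+)\quad\text{on }\supp\chi.$$
If $(1-\chi)f+\chi h\in\cR(\cO)$, then $f\in\cR(\cO')$.
\end{lemma}

\begin{proof}
Let $Q_\pm$ be small closed balls around $p_\pm$. By the disc theorem, there is a chart in $U$, with image $\R^n$, in which $Q$ and $Q_\pm$ are the unit balls centered at $0$ and $\pm3e_n$. Here $e_1$ is the $x$-direction. Take $\zeta\in C_c^\infty(\R^n)$ equal to $1$ for $|z|\le5$, and let $\Phi_t$ be the flow of $\zeta e_n$ at time $3\sin2\pi t$. Then $\Phi_t$ preserves $x$ and $\Phi_{\pm1/4}(Q)=Q_\pm$. Hence $f\circ\Phi_{-1/4}<h<f\circ\Phi_{1/4}$ on $\supp\chi$, and there are smooth $\chi_\pm\ge0$ with
$$\chi_++\chi_-=\chi,\qquad\chi_+\,f\circ\Phi_{1/4}+\chi_-\,f\circ\Phi_{-1/4}=\chi h.$$
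For a smooth positive probability density $\beta$ on $\R/\mathbb Z$, set
\begin{gather*}
\mu(z,t)=(1-\chi)\beta(t)+\chi_+\beta(t-\tfrac14)+\chi_-\beta(t+\tfrac14),\\
\bar f(z)=\int_0^1f(\Phi_tz)\mu(z,t)\,dt.
\end{gather*}
Then $\bar f=f$ outside $\supp\zeta$, and $\bar f\to(1-\chi)f+\chi h$ in $C^1$ as $\beta$ concentrates at $0$. By Lemma \ref{L2.2}(i), we can fix $\beta$ so that $\bar f\in\cR(\cO)$.

Let $t(z,\cdot)$ be the inverse of $t\mapsto\int_0^t\mu(z,t')dt'$. For $z\notin Q$, it is a function $t_0$ independent of $z$. The function $\gamma(z,s)=t_0^{-1}(t(z,s))-s$ has period $1$ in $s$, vanishes for $z\notin Q$ and satisfies $1+\gamma_s>0$. So for large $\lambda$, both
$$z\mapsto z+\lambda^{-1}\gamma(z,\lambda x)e_1\quad\text{and}\quad z\mapsto\Phi_{t_0(\lambda x)}(z)$$
are compactly supported diffeomorphisms. If $\psi_\lambda$ is the first followed by the second, then $f\circ\psi_\lambda=F(z,\lambda x,1/\lambda)$, where
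$$F(z,s,\ve)=f\big(\Phi_{t(z,s)}(z+\ve\gamma(z,s)e_1)\big).$$
The mean of $F(z,\cdot,0)$ is $\bar f(z)$. By Lemma \ref{L2.2}(ii), $f\circ\psi_\lambda\in\cR(\cO')$ for large $\lambda$, and hence $f\in\cR(\cO')$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2.1}]
Write $U$ as a union of $N_0$ open sets diffeomorphic to $\R^n$ and set $N=4n^2N_0+2$. Choose $p_\pm\in U$ with $f(p_-)<h<f(p_+)$ on $K$.

Let $p$ range over $\{p_+,p_-\}\cap K$. Since $f(p)\ne h(p)$, such a point is interior to $K$. By Lemma \ref{L2.2}(i), we may perturb $h$ within $\cR(\cO_0)$ and assume $dh(p)\ne0$. Choose $q_\pm(p)\in U\setminus\{p_+,p_-\}$ with $h(q_-(p))<h(p)<h(q_+(p))$. Then choose a cutoff function $\chi_p$ equal to $1$ in an open neighborhood $V_p$ of $p$. We take it supported in a closed ball which contains none of the points $q_\pm$ and on which $h(q_-(p))<h<h(q_+(p))$.

The complement of two points in $\R^n$ is a union of $4n^2$ convex open sets. Hence there are cutoff functions $\chi_1,\dots,\chi_{N-2}$ with $\prod(1-\chi_j)=0$ on $K\setminus\bigcup V_p$, each supported both in a closed ball in $U\setminus\{p_+,p_-\}$ and in the set $\{f(p_-)<h<f(p_+)\}$. Let $\chi_{N-1}$ and $\chi_N$ be the functions $\chi_p$, completed by zero if necessary. Set
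$$f_0=f,\qquad f_j=(1-\chi_j)f_{j-1}+\chi_jh.$$
Then $f_j(U)\subset J$ and $f_N=h$. For $j\le N-2$, we have $f_j(p_\pm)=f(p_\pm)$. For $j\ge N-2$, we have $f_j=h$ at the points $q_\pm$. So Lemma \ref{L2.3} applies at each step and yields $f_{N-j}\in\cR(\cO_j)$ by induction on $j$.
\end{proof}

\section{Ellipticity Outside a Ball}\label{S3}

We assume $k<n$ in this section. To apply Theorem \ref{T2.1} to functions with negative values, we need a chain of elliptic sets for an arbitrary bounded interval, together with an embedding whose shape operator lies in the first of them.

\begin{thm}\label{T3.1}
Let $k<n$ and $X_0$ be an embedding with $A_{X_0}\in\Gamma_k$ and $\sigma_k(X_0)<b$. Let $Q\subset M$ be a closed ball, $J$ be a bounded interval and $N\ge1$. Then there exist elliptic sets $\cO_0\prec\cdots\prec\cO_N$ and an embedding $X$ such that
$$A_X\in\Gamma_k,\ \ \sigma_k(X)<b\quad\text{on }M,\qquad A_X\in\cO_0\quad\text{on }M\setminus\Int Q.$$
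\end{thm}

\begin{lemma}\label{L3.2}
For any symmetric matrix $B$ and $\eta>0$, there is a smooth $\mathbb Z^n$-periodic function $w$ such that $|D^2w-B|<\eta$ outside the integer translates of a closed ball, these translates being disjoint.
\end{lemma}

\begin{proof}
The holonomic approximation theorem \cite[Theorem 3.1.1]{EM} states that a section of a jet bundle near a polyhedron of positive codimension can be uniformly approximated by the jet of a function near an isotopic copy of the polyhedron. We apply it on $\R^n/\mathbb Z^n$ to the $2$-jet $(0,0,B)$ and the union of the coordinate hypertori. The complement of the moved polyhedron is an open cell, and each compact subset of this cell lies in a closed ball. A cutoff then defines $w$ on the whole torus.
\end{proof}

\begin{lemma}\label{L3.3}
Let $E\subset M$ be the complement of the interior of a closed ball and $G\supset E$ be open. Given finitely many disjoint closed balls of sufficiently small diameter, there is a diffeomorphism of $M$ which maps $E$ into $G$ and off all these balls.
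\end{lemma}

\begin{proof}
The balls not contained in $G$ do not meet $E$. Delete them from $G$ and let $G'$ be the component of the remainder which contains $E$. Each ball is contained in $G'$ or disjoint from it. By the disc theorem, a diffeomorphism supported in $G'$ moves those of the first kind into $G'\setminus E$. We take its inverse.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3.1}]
Let $\mathcal A$ be the set of matrices $A_*=I-\frac nk e\otimes e$ with $|e|=1$. By (\ref{2.1}), $\sigma_k(A_*)=0$ and $A_*\in\bar\Gamma_k$. The eigenvalues of $T(A_*)$ are
$$\binom{n-1}{k-1}\quad\text{and}\quad\frac{n-k}{k(n-1)}\binom{n-1}{k-1}.$$
Since $k<n$, there are $c,\kappa>0$ such that $T\ge c$ within distance $(N+1)\kappa$ of $\mathcal A$. Set
$$\cO_j=\{tA;\ t>t_0,\ \operatorname{dist}(A,\mathcal A)<(j+1)\kappa\}.$$
By (\ref{2.1}) and homogeneity, $\cO_j\prec\cO_{j+1}$ provided $c\kappa t_0^k>|J|$.

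Let $E=M\setminus\Int Q$ and $A_0=A_{X_0}$. We use the metric induced by $X_0$. The complement of a point in $M$ carries a unit vector field, which defines $A_*$ near $E$. Take $0\le\zeta\le1-\ve$, equal to $1-\ve$ on $E$ and supported where $A_*$ is defined. For $0\le t\le1$, the matrix $(1-t\zeta)A_0+t\zeta A_*$ lies in $\Gamma_k$. Let $A_t$ be its positive multiple with $\sigma_k(A_t)=\sigma_k(A_0)$. For $t=1$, the factor tends to infinity uniformly on $E$ as $\ve\to0$. We fix $\ve$ such that $A_1\in\cO_0$ on $E$.

It suffices to find, for each $\delta>0$, a diffeomorphism $\psi$ and a function $u$ with $\|u\|_{C^1}<\delta$ such that
\begin{equation}\label{3.1}
\min_t|A_0-\nabla^2u-A_t|<\delta\ \text{ on }M,\qquad|A_0-\nabla^2u-A_1|<\delta\ \text{ on }\psi(E).
\end{equation}
Indeed, the shape operator of $X_0+u\nu$ is then $A_0-\nabla^2u+O(\delta)$, and we can take $X=(X_0+u\nu)\circ\psi$ for small $\delta$.

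By a partition of unity, write $\partial_tA_t=-\sum_{\beta=1}^mc_\beta(z,t)B_\beta$, where $c_\beta$ is compactly supported in a chart in which the quadratic form $B_\beta$ has constant coefficients. Let $w_\beta$ be given by Lemma \ref{L3.2} for $B_\beta$ and a small $\eta$. Take a large integer $L$. For $i=jm+\beta$ with $0\le j<L$, set
$$\hat c_i=L^{-1}c_\beta(\cdot,j/L),\qquad\hat A_i=\hat A_{i-1}-\hat c_iB_\beta,\qquad\hat A_0=A_0.$$
Then $\hat A_i=A_{j/L}+O(1/L)$. Starting from $u_0=0$ and $\psi_0=\mathrm{id}$, we construct functions $u_i$ and diffeomorphisms $\psi_i$ with
$$\psi_i(E)\subset G_i=\{|A_0-\nabla^2u_i-\hat A_i|<C_0\eta(i+1)/L\},$$
where $C_0$ is independent of $\eta$ and $L$.

Choose $0\le\chi_i\le1$, supported in $G_{i-1}$ and equal to $1$ near $\psi_{i-1}(E)$. Set
$$u_i=u_{i-1}+\lambda_i^{-2}\chi_i\hat c_i\,w_\beta(\lambda_iz).$$
As $\lambda_i\to\infty$, the increment tends to $0$ in $C^1$ and its Hessian is $\chi_i\hat c_i(D^2w_\beta)(\lambda_iz)+o(1)$. Hence $G_i$ contains the set $\{\chi_i=1\}$, except for finitely many disjoint closed balls of diameter $O(1/\lambda_i)$. For large $\lambda_i$, Lemma \ref{L3.3} provides $\psi_i$.

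Let $u=u_{mL}$ and $\psi=\psi_{mL}$. Given $z\in M$, let $i$ be the last index with $z\in\supp\chi_i$; if there is none, $u=0$ near $z$. Then $z\in G_{i-1}$ and $u=u_i$ near $z$, so
$$|A_0-\nabla^2u-\hat A_{i-1}|(z)\le C_0m\eta+C_\eta/L.$$
Together with $\psi(E)\subset G_{mL}$, this gives (\ref{3.1}) if we choose $\eta$ small, then $L$ large, and then the $\lambda_i$ successively large.
\end{proof}

\section{Linear Equations of Mixed Type}\label{S4}

We now turn to the case $k=n$ and begin with the linear theory. Let $\Omega$ be a bounded open box in $\{|x|<R\}\subset\R\times\R^{n-1}$ and consider
$$L\rho=\rho_{xx}+g\,(a^{ij}\rho_{ij}+b^l\rho_l+c\rho),$$
with smooth coefficients on $\bar\Omega$. The indices $i,j$ refer to the variables $y$, and $l$ refers to all the variables. Nothing is assumed about the sign or the zeros of $g$.

We write $|\cdot|_s$ for the $C^s(\bar\Omega)$-norm, $\|\cdot\|_s$ for the $H^s(\R^n)$-norm and $\|\cdot\|=\|\cdot\|_0$. For a large parameter $\theta$, we assume $(a^{ij})\ge B^{-1}I$ and
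\begin{equation}\label{4.1}
|g|_s+|a|_s+|b|_s+|c|_s\le B\theta^{(s-r)^+}\quad\text{for }s\le2m+1.
\end{equation}

\begin{thm}\label{T4.1}
There exists an integer $r\ge4$, depending only on $n$, with the following property. Let $2m\ge r$ and $\theta\ge\theta_*$, and let $L$ be as above. For any $e\in C^\infty(\bar\Omega)$, there exist a function $\rho$ and a vector field $\xi$ such that
$$L\rho+\xi\cdot\nabla g=e\quad\text{in }\Omega$$
and
$$|\rho|_s+|\xi|_s\le C\theta^{s+n+2}\max_{t\le2m}\theta^{-t}|e|_t\quad\text{for }s\le2m-n-2.$$
Here $\theta_*$ and $C$ depend only on $n$, $\Omega$, $m$ and $B$.
\end{thm}

We extend the coefficients to $\R^n$, constant outside a compact set, so that the assumptions hold on $\R^n$ with a larger $B$. Let $\phi=\tau\phi_0(x)$, where $\phi_0\in C_c^\infty(\R)$ equals $\exp(\mu x)$ for $|x|\le2R$. Set
$$P_0w=(\partial_x-\phi')^2w+\partial_i(ga^{ij}w_j),\qquad I(w)=\int\phi'g_xa^{ij}w_iw_j.$$
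The weight is the usual convex one in the theory of Carleman estimates \cite[Chapter VIII]{Ho}.

\begin{lemma}\label{L4.2}
There exist $\mu$ and $C$ such that, for all large $\tau$ and all Schwartz functions $w$,
$$\tau^3\|w\|^2+\tau\|gw\|_1^2\le C\big(\|P_0w\|^2+|I(w)|+\tau\|w\nabla g\|_1^2\big)+C_\tau\|w\|^2_{H^2(|x|>2R)}.$$
The constants and the lower bound for $\tau$ do not depend on $\theta$.
\end{lemma}

\begin{proof}
We denote by $\mathcal E$ any quantity bounded by $C_\tau\|w\|^2_{H^2(|x|>2R)}$. The symmetric part of $P_0$ is
$$Sw=w_{xx}+\phi'^2w+\partial_i(ga^{ij}w_j),$$
and the skew part is $-2\phi'\partial_x-\phi''$. Integrating their product by parts, we get
\begin{equation}\label{4.2}
\begin{split}
\|P_0w\|^2\ge\|Sw\|^2&+\int\big(4\phi''w_x^2+(4\phi'^2\phi''-\phi'''')w^2\big)\\
&-2I(w)-2\int\phi'ga^{ij}_xw_iw_j.
\end{split}
\end{equation}

To estimate the last integral, we fix $x$ and write $(\cdot,\cdot)$ and $|\cdot|$ for the product and the norm of $L^2(\R^{n-1})$. The operator $G=\partial_ia^{ij}\partial_j-1$ is invertible from $H^2(\R^{n-1})$ to $L^2(\R^{n-1})$. With $G_x=\partial_ia_x^{ij}\partial_j$, the operator $\mathcal M=G_xG^{-1}$ and its $x$-derivative are bounded on $L^2(\R^{n-1})$. We have
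\begin{equation}\label{4.3}
G(gw)=Sw-w_{xx}-\phi'^2w+\partial_i(a^{ij}g_jw)-gw
\end{equation}
and
$$\int ga_x^{ij}w_iw_j\,dy=-(\mathcal MG(gw),w)+(\partial_i(a_x^{ij}g_jw),w).$$
We substitute (\ref{4.3}), multiply by $\phi'$ and integrate the term containing $w_{xx}$ by parts in $x$. Since $\phi''=\mu\phi'$ for $|x|\le2R$, we obtain for $\mu\ge1$
\begin{align*}
\Big|\int\phi'ga_x^{ij}w_iw_j\Big|\le C_0\int_{-2R}^{2R}\phi'\Big(&|Sw||w|+|w_x|^2+(\phi'^2+\mu^2)|w|^2\\
&+|\nabla_y(w\nabla g)|^2\Big)dx+\mathcal E,
\end{align*}
where $C_0\ge1$ is independent of $\mu$ and $\tau$. Take $\mu=C_0$. For large $\tau$, (\ref{4.2}) yields
$$\|Sw\|^2+\tau\|w_x\|^2+\tau^3\|w\|^2\le C\big(\|P_0w\|^2+|I(w)|+\tau\|w\nabla g\|_1^2\big)+\mathcal E.$$
Finally, we multiply (\ref{4.3}) by $gw$ and integrate to get
$$\|gw\|_1^2\le C\big(\|Sw\|\|w\|+\|w_x\|^2+\tau^2\|w\|^2+\|w\nabla g\|_1^2\big).$$
The last two inequalities imply the lemma.
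\end{proof}

Next, we pass to negative norms. Set $\Lambda=(1-\theta^{-2}\Delta)^m$ and $P=\exp(\phi)L^*\exp(-\phi)$.

\begin{lemma}\label{L4.3}
For a suitable $\tau$ and all large $\theta$,
$$\|\Lambda^{-1}v\|\le C\big(\|\Lambda^{-1}Pv\|+\|\Lambda^{-1}(v\nabla g)\|_2\big)\quad\text{for any }v\in C_c^\infty(\Omega).$$
\end{lemma}

\begin{proof}
Set $w=\Lambda^{-1}v$ and $\mathcal D=\|\Lambda^{-1}(v\nabla g)\|_2$. We assume $\theta\ge\tau$, and $C$ will be independent of both. For any function $p$, the Leibniz formula gives
\begin{equation}\label{4.4}
\Lambda^{-1}(pv)=pw+\sum_{1\le|\alpha|\le2m}E_\alpha(w\,\partial^\alpha p),
\end{equation}
where $E_\alpha$ is a Fourier multiplier whose symbol at frequency $\zeta$ is bounded by $C(\theta+|\zeta|)^{-|\alpha|}$. For $|\alpha|=1$, these are the skew-adjoint operators
$$E_l=2m\,\partial_l(\theta^2-\Delta)^{-1}.$$
Suppose $|\partial^\alpha p|\le C\theta^{(|\alpha|-2)^+}$ for $|\alpha|\le2m$. Then the terms with $|\alpha|\ge2$ are $O(\|w\|)$ in $H^2$. The whole sum is $O(\|w\|)$ in $H^1$ and $O(\|w\|/\theta)$ in $L^2$. We draw four consequences.

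First, with $p=g_l$,
\begin{equation}\label{4.5}
\|w\nabla g\|_1\le C(\mathcal D+\|w\|).
\end{equation}

Second, let $p_1,p_2,p_3$ be smooth functions of $x$, equal to $0$ for $|x|\le R$ and to $1$ for $|x|\ge2R$, each equal to $1$ on the support of the preceding one. The left-hand side of (\ref{4.4}) vanishes for each of them, so
\begin{equation}\label{4.6}
\|w\|_{H^2(|x|>2R)}\le C\|p_1w\|_2\le C\|p_2w\|_1\le C\|p_3w\|\le C\theta^{-1}\|w\|.
\end{equation}

Third, with $b^0$ the coefficient of $\partial_x$,
$$Pv=v_{xx}-2(\phi'v)_x+(\phi'^2+\phi'')v+(ga^{ij}v)_{ij}-(gb^lv)_l+g(\phi'b^0+c)v.$$
We apply (\ref{4.4}) to each term. The first derivatives of $ga^{ij}$ are combinations of $g$ and $\nabla g$. Therefore
\begin{equation}\label{4.7}
\|\Lambda^{-1}Pv-P_0w\|\le C\big(\|gw\|_1+\|w\nabla g\|_1+\tau\|w\|\big).
\end{equation}

Fourth, let $\mathcal Q=\partial_i\phi_0'a^{ij}\partial_j$. An integration by parts shows that
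$$\tau^{-1}I(w)=-\langle g_xw,\mathcal Qw\rangle+\frac12\int(\mathcal Qg_x)w^2.$$
By (\ref{4.4}), $g_xw+\sum_lE_l(g_{xl}w)$ has $H^2$-norm at most $C(\mathcal D+\|w\|)$. For $p=g_{xl}$, the skew-adjointness of $E_l$ gives
$$2\langle E_l(pw),\mathcal Qw\rangle=\big\langle\big([\mathcal Q,E_l]\,p+E_l[\mathcal Q,p]+[E_l,p]\,\mathcal Q\big)w,w\big\rangle.$$
The symbol of $E_l$ is bounded in $S^{-1}_{1,0}$ uniformly in $\theta$, so the three operators on the right have order zero. Their $L^2$-norms are controlled by a number of derivatives of $a$ and $g$ which depends only on $n$. We fix $r\ge4$ to be at least this number. Then (\ref{4.1}) implies
\begin{equation}\label{4.8}
|I(w)|\le C\tau(\mathcal D^2+\|w\|^2).
\end{equation}

Inserting (\ref{4.5})--(\ref{4.8}) in Lemma \ref{L4.2}, we obtain
\begin{align*}
\tau^3\|w\|^2+\tau\|gw\|_1^2\le{}& C\big(\|\Lambda^{-1}Pv\|^2+\tau\mathcal D^2+\|gw\|_1^2+\tau^2\|w\|^2\big)\\
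&+C_\tau\theta^{-2}\|w\|^2.
\end{align*}
It remains to take $\tau$ large and then $\theta$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T4.1}]
Extend $\exp(-\phi)e$ to a function $\tilde e$ on $\R^n$ with $\|\Lambda\tilde e\|\le C\max_{t\le2m}\theta^{-t}|e|_t$. We have $|\langle\tilde e,v\rangle|\le\|\Lambda\tilde e\|\|\Lambda^{-1}v\|$. By Lemma \ref{L4.3} and the Hahn--Banach theorem, there are $\rho_0$ and $\xi_0$ with $\|\rho_0\|+\|\xi_0\|_{-2}\le C\|\Lambda\tilde e\|$ and
$$\langle\tilde e,v\rangle=\langle\rho_0,\Lambda^{-1}Pv\rangle+\langle\xi_0,\Lambda^{-1}(v\nabla g)\rangle\quad\text{for any }v\in C_c^\infty(\Omega).$$
Then $\rho=\exp(\phi)\Lambda^{-1}\rho_0$ and $\xi=\exp(\phi)\Lambda^{-1}\xi_0$ solve the equation. For $s+n+2\le2m$, the norm of $\Lambda^{-1}:H^{-2}\to H^{s+n}$ is at most $C\theta^{s+n+2}$. The estimate now follows from the Sobolev embedding.
\end{proof}

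\section{The Nonlinear Equation in a Thin Strip}\label{S5}

This section realizes an arbitrary Gauss--Kronecker curvature on the complement of a ball in $S^n$.

\begin{thm}\label{T5.1}
Let $f\in C^\infty(S^n)$ and $B\subset S^n$ be a small open geodesic ball with $0<f<b$ on $\bar B$. Then there exists an embedding $X$ of $S^n$ such that
$$\sigma_n(X)=f\quad\text{outside }B,\qquad A_X\in\Gamma_n,\ \ \sigma_n(X)<b\quad\text{on }\bar B.$$
\end{thm}

We describe a hypersurface by the support functions $H(x,\cdot)$ of its sections by parallel hyperplanes. In other words, we consider
$$(x,\omega)\mapsto(x,H\omega+\nabla H),\qquad\omega\in S^{n-1},$$
where $\nabla$ is the connection of $S^{n-1}$ and $\nabla^2H+HI>0$. The outer normal is proportional to $(-H_x,\omega)$. The second fundamental form is block diagonal, with blocks $-H_{xx}$ and $\nabla^2H+HI$, both divided by $(1+H_x^2)^{1/2}$. The metric has determinant $(1+H_x^2)\det(\nabla^2H+HI)^2$. Hence
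\begin{equation}\label{5.1}
\sigma_n=-\frac{H_{xx}}{\Psi},\qquad\Psi=(1+H_x^2)^{\frac{n+2}2}\det(\nabla^2H+HI).
\end{equation}
Let $y\in\R^{n-1}$ be stereographic coordinates for $\omega$, put $z=(t,y)$ with $x=\ve t$, and set
\begin{equation}\label{5.2}
H=\sqrt{1-x^2}+\ve^2w(t,y).
\end{equation}
Suppose $F-1$ and $W$ belong to $C_c^\infty(\R^n)$ and $W_{tt}=1-F$. Let $\Omega$ be a box containing their supports. Our unknown is $u=(w-W,Z)$, where $Z$ has values in $\R^n$. The equation $\sigma_n(z)=F(z+Z(z))$ reads
\begin{equation}\label{5.3}
\mathcal F(u)\equiv w_{tt}-(1-\ve^2t^2)^{-\frac32}+F(z+Z)\Psi=0\quad\text{in }\Omega.
\end{equation}

\begin{lemma}\label{L5.2}
For small $\ve>0$, (\ref{5.3}) has a solution $u\in C^\infty(\bar\Omega)$, with $|u|_2\to0$ as $\ve\to0$.
\end{lemma}

\begin{proof}
We use a Nash--Moser iteration \cite{Mo}, as Lin did for degenerate Monge--Amp\`ere equations \cite{L85,L86}. The right inverse in Theorem \ref{T4.1} depends on $m$, so we will let $m$ increase during the iteration. All constants below are independent of $\ve$.

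Assume $|u|_2\le2$ and $\ve$ is small. We have $|\mathcal F(0)|_0\le C\ve^2$. Since $H_x/\ve$ is a smooth function of $\ve$, $t$ and $w_t$, the linearization has the form
$$\mathcal F'(u)(\rho,Y)=L\rho+\Psi\,Y\cdot(\nabla F)(z+Z).$$
Here $L$ is as in Section \ref{S4}, with $g=\ve^2F(z+Z)$ and $(a^{ij})$ uniformly positive. Thus
\begin{equation}\label{5.4}
\mathcal F'(u)(\rho,Y)=L\rho+\xi\cdot\nabla g\quad\text{for }Y=\ve^2\Psi^{-1}(I+DZ)\xi.
\end{equation}
The coefficients of $L$, the matrix in (\ref{5.4}) and $\mathcal F(u)$ are smooth functions of $\ve$, $z$, $u$, $Du$ and $D^2u$. Their $C^s$-norms are therefore bounded by $C_s(1+|u|_{s+2})$.

Set $\ell=n+6$, $d=3\ell+12$ and $N_0=4\ell+14+r$. For an integer $N\ge N_0$, consider the conditions
\begin{equation}\label{5.5}
|u|_{r+2}\le1,\qquad|u|_{N+d}\le\theta^d,\qquad|\mathcal F(u)|_0\le\theta^{-N}.
\end{equation}
We claim that there exists $\Theta(N)\ge4$ with the following property. If a smooth $u$ satisfies (\ref{5.5}) with $\theta\ge\Theta(N)$, then there is a smooth $\hat u$ such that, with $\hat\theta=\theta^{3/2}$,
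\begin{equation}\label{5.6}
|\hat u-u|_{N-\ell-2}\le\theta^{-1},\quad|\hat u-u|_{N+d+1}\le\tfrac12\hat\theta^d,\quad|\mathcal F(\hat u)|_0\le\hat\theta^{-N-1}.
\end{equation}

By interpolation, (\ref{5.5}) gives for $s\le N+d-2$
$$|u|_{s+2}\le C\theta^{(s-r)^+},\qquad|\mathcal F(u)|_s\le C\theta^{s+2-N},$$
where $C$ depends on $N$. We apply Theorem \ref{T4.1} with $2m=N+d-4$ or $N+d-3$. By (\ref{5.4}), there is a solution $v$ of $\mathcal F'(u)v=-\mathcal F(u)$ with
$$|v|_s\le C\theta^{s+\ell-N}\quad\text{for }s\le N+d-\ell.$$
Let $\Pi$ be a standard smoothing operator on $\bar\Omega$ at frequency $\hat\theta$. It satisfies $|\Pi v|_s\le C\hat\theta^{(s-s')^+}|v|_{s'}$, and $|v-\Pi v|_s\le C\hat\theta^{s-s'}|v|_{s'}$ for $s\le s'$. Set $\hat u=u+\Pi v$. Then
$$|\Pi v|_{N-\ell-2}\le C\theta^{-2},\qquad|\Pi v|_{N+d+1}\le C\hat\theta^{\ell+1}\theta^d=C\hat\theta^{d-3},$$
and Taylor's formula yields
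\begin{align*}
|\mathcal F(\hat u)|_0&\le C(|v-\Pi v|_2+|v|_2^2)\\
&\le C\big(\hat\theta^{-(N+d-\ell-2)}\theta^d+\theta^{2(\ell+2-N)}\big)\le C\hat\theta^{-N-2}.
\end{align*}
This proves (\ref{5.6}) for large $\theta$.

Choose $\theta_0\ge\Theta(N_0)$ so large that the sequence $\theta_{j+1}=\theta_j^{3/2}$ satisfies $\sum\theta_j^{-1}\le1$. For small $\ve$, (\ref{5.5}) holds for $u_0=0$, $N_0$ and $\theta_0$. Given $u_j$ and $N_j$, let $u_{j+1}=\hat u_j$. Set $N_{j+1}=N_j+1$ if
\begin{equation}\label{5.7}
\theta_{j+1}\ge\Theta(N_j+1)\quad\text{and}\quad|u_{j+1}|_{N_j+d+1}\le\theta_{j+1}^d,
\end{equation}
and $N_{j+1}=N_j$ otherwise. In both cases, (\ref{5.6}) shows that (\ref{5.5}) holds for $u_{j+1}$, $N_{j+1}$ and $\theta_{j+1}$.

If $N_j=N$ for all $j\ge j_0$, then for large $j$
$$|u_j|_{N+d+1}\le|u_{j_0}|_{N+d+1}+\frac12\sum_{i\le j}\theta_i^d\le\theta_j^d.$$
So (\ref{5.7}) would eventually hold, which is a contradiction. Hence $N_j\to\infty$. By (\ref{5.6}), $u_j$ converges in every $C^s(\bar\Omega)$ to a solution $u$ with $|u|_2\le\sum\theta_j^{-1}$. As $\ve\to0$, we may let $\theta_0\to\infty$.
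\end{proof}

\begin{proof}[Proof of Theorem \ref{T5.1}]
After a dilation, we may assume $b>1$. Let $\psi$ be the inverse of the stereographic projection from the center of $B$. It maps a closed ball $Q\subset\R^n$ onto $S^n\setminus B$. Take $\zeta\in C_c^\infty(\R^n)$ with $0\le\zeta\le1$ and $\zeta=1$ on $Q$, and set
$$F_0=\zeta\,f\circ\psi+1-\zeta,\qquad m_i(y)=\int t^i(F_0(t,y)-1)\,dt,\quad i=0,1.$$
Choose $\beta_0,\beta_1\in C_c^\infty((1,2))$ with $\int t^j\beta_i\,dt=\delta_{ij}$ for $j=0,1$. For large $\lambda$, the function
$$F=F_0-\lambda^{-1}m_0(y)\beta_0(t/\lambda)-\lambda^{-2}m_1(y)\beta_1(t/\lambda)$$
equals $f\circ\psi$ on $Q$, and its values outside $\Int Q$ lie in a compact subset of $(0,b)$. The first two moments of $F-1$ in $t$ vanish. Hence $W_{tt}=1-F$ has a compactly supported solution $W$.

We apply Lemma \ref{L5.2} in a box $\Omega$ which also contains $Q$. Let $\chi\in C_c^\infty(\Omega)$ be equal to $1$ near $Q$. Replace $u$ by $\chi u$ and extend it by zero. For small $\ve$, the sections defined by (\ref{5.2}) are strictly convex. So we obtain an embedded standard sphere $\Sigma$, which coincides with the unit sphere outside the coordinate patch $\iota:\Omega\to\Sigma$. The map $\kappa(z)=z+Z(z)$ is a diffeomorphism of $\Omega$ close to the identity.

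By (\ref{5.1}) and (\ref{5.3}), the curvature of $\iota\circ\kappa^{-1}$ equals $F$ on $Q$ and tends to $F$ uniformly in $\Omega$ as $\ve\to0$. By the disc theorem, the restriction of $\iota\circ\kappa^{-1}\circ\psi^{-1}$ to $S^n\setminus B$ extends to a diffeomorphism $X:S^n\to\Sigma$. Then $\sigma_n(X)=f$ outside $B$ and $0<\sigma_n(X)<b$ on $\bar B$. Since $X(\bar B)$ is connected and contains an open part of the unit sphere, $A_X\in\Gamma_n$ on $\bar B$.
\end{proof}

\section{Proof of Theorem \ref{T2}}\label{S6}

We begin with two observations. First, $A_X>0$ at a point where $|X|$ is maximal. Hence $\max\sigma_k(X)>0$ for every embedding, and $A_X\in\Gamma_k$ on $M$ if $\sigma_k(X)>0$. Second, if $A_X\in\Gamma_k$, then $d\sigma_k(X)$ depends submersively on the third derivatives of $X$. By Thom's transversality theorem, after a small perturbation of $X$, the function $\sigma_k(X)$ has finitely many critical points, none of them on a given hypersurface of $M$.

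\begin{proof}[Proof of Theorem \ref{T2}]
\emph{Necessity.} Let $f=\sigma_k(X)$ be nonconstant. Since $\delta_k(M)>0$, only the case $f>0$ needs an argument. Let $U$ be the complement of a closed ball on which $df\ne0$. Choose $\chi\in C_c^\infty(U)$ with $0\le\chi\le1$, equal to $1$ near the maximum points of $f$ and to $0$ near its minimum points. By Lemma \ref{L2.2}(i), $f-\ve\chi$ is the curvature of an embedding for small $\ve>0$. It has the same minimum as $f$ and a smaller maximum. This proves (\ref{1.2}).

\emph{Sufficiency for $\min f>0$.} By (\ref{1.2}) and a dilation, there is an embedding $X_0$ such that $h=\sigma_k(X_0)$ satisfies $\min f<h<\max f$. We may assume that $h$ is not constant. By Sard's theorem, $f$ and $h$ attain a common regular value, and near the corresponding points each of them is a coordinate function. By the disc theorem, we may compose $f$ with a diffeomorphism and assume that $f=h$ near a closed ball $Q$ on which $dh\ne0$. Theorem \ref{T2.1}, with $U=M\setminus Q$, $J=(0,\infty)$ and $\cO_j=\Gamma_k$, gives the required embedding.

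\emph{Sufficiency for $\min f\le0$.} Let $b=\max f=f(p_0)>0$. In the component of $\{f>0\}$ containing $p_0$, choose a small open ball $B$ with $0<f<b$ on $\bar B$. We claim that there is an embedding $X_1$ whose curvature $h_1=\sigma_k(X_1)$ satisfies
\begin{equation}\label{6.1}
h_1=f\quad\text{outside }B,\qquad A_{X_1}\in\Gamma_k,\ \ h_1<b\quad\text{on }\bar B.
\end{equation}

If $k=n$, the Gauss map of an embedding with $\sigma_n>0$ identifies $M$ with $S^n$. We take $B$ to be a geodesic ball, and the claim is Theorem \ref{T5.1}.

If $k<n$, take a closed ball $Q\subset B$. Let $U=M\setminus Q$, $J=f(M)$ and $N$ be as in Theorem \ref{T2.1}. By a dilation, $M$ has an embedding with $0<\sigma_k<b$. Let $X$ and $\cO_0\prec\cdots\prec\cO_N$ be given by Theorem \ref{T3.1}. After a small perturbation, $h=\sigma_k(X)$ has no critical points on $\partial Q$. Set
$$h_1=(1-\chi)f+\chi h,$$
where $\chi\in C_c^\infty(B)$, $0\le\chi\le1$ and $\chi=1$ near $Q$. Then $h_1=h$ outside a compact subset of $U$, $h_1(U)\subset J$ and
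$$\inf_Uh_1\le0<h<b=\sup_Uh_1.$$
By Theorem \ref{T2.1}, $h_1=\sigma_k(X_1)$ for an embedding $X_1$ which agrees with $X$ on $Q$. We have $0<h_1<b$ on the connected set $\bar B$, and $A_{X_1}\in\Gamma_k$ on $Q$. So (\ref{6.1}) holds in this case too.

Finally, let $c>0$ be a regular value of $f$ with $c<h_1$ on $\bar B$. We take $c$ so small that the component $U_1$ of $\{f>c\}$ containing $p_0$ also contains $\bar B$. Then $dh_1=df\ne0$ on $\partial U_1$. Since $h_1>0$ in $U_1$, we have $A_{X_1}\in\Gamma_k$ there. Moreover,
$$\inf_{U_1}f=c<h_1<b=\sup_{U_1}f\quad\text{on }\bar B.$$
We apply Theorem \ref{T2.1} to $X_1$ and $U_1$, with $K=\bar B$, $J=(0,\infty)$ and $\cO_j=\Gamma_k$. It yields an embedding satisfying (\ref{1.1}).
\end{proof}

\begin{remark}\label{R}
A change of sign is not sufficient on every closed hypersurface. Let $k=n\ge4$ and $M=S^2\times S^{n-2}$. Let $f$ change sign, with $0$ a regular value and $\{f>0\}$ connected, and suppose $\sigma_n(X)=f$. Then $A_X>0$ on $\{f>0\}$, and $A_X$ has corank one on $\{f=0\}$. Hence exactly one principal curvature is negative on $\{f<0\}$. A generic height function then has critical points only of index $0$, $1$, $n-1$ and $n$. This contradicts $H_2(M)\ne0$.
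\end{remark}

\end{document}
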